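\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}\newtheorem{thm}{Theorem}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hl}{\mathfrak{l}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\dd}{\,\mathrm{d}}
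\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\lr}[1]{\langle#1\rangle}

\title{Derivation of the Lieb--Liniger dynamics from the 3d quantum many-body dynamics of strongly confined bosons, uniformly in the particle number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study bosons at positive linear density in a three-dimensional waveguide of width $\eps$. The pair interaction is repulsive, has range $\mu$ and may have a hard core. We prove that for small $\delta=\eps+\mu/\eps$ the time evolution is described by the one-dimensional Lieb--Liniger Hamiltonian. The approximation holds locally in trace norm, with an error $\delta^\kappa$ for times up to $\delta^{-\kappa}$, where $\kappa>0$. It is uniform in the number of particles and in the coupling constant. The initial state need only have bounded particle number and energy per unit length; condensation is not assumed. The main step is a Lieb--Robinson type estimate for quasi-one-dimensional continuum gases at positive density, with no ultraviolet cutoff. This estimate also yields the dynamics of the infinite three-dimensional gas in a waveguide of fixed width.
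\end{abstract}

\section{Introduction}
Consider identical bosons in a straight waveguide, with longitudinal coordinate $x\in\R$, transverse coordinate $y\in\R^2$ and $z=(x,y)$. In units where $\hbar=2m=1$, the Hamiltonian of $N$ particles is
\begin{equation}\label{H}
H(t)=\sum_{j=1}^N\Big(-\Delta_{z_j}+\frac{V^\perp(y_j/\eps)-E_0}{\eps^2}+V^\parallel(t,x_j)\Big)+\sum_{i<j}w_\mu(z_i-z_j),\qquad w_\mu(z)=\frac1{\mu^2}\,w\Big(\frac z\mu\Big).
\end{equation}
Here $E_0$ is the lowest eigenvalue of $-\Delta_y+V^\perp$, with normalised eigenfunction $\chi$, and $w\ge0$ has scattering length $a$. If $\mu\ll\eps\ll1$, the gas is expected to evolve according to the Lieb--Liniger Hamiltonian \cite{LL,Ol}
\begin{equation}\label{HLL}
H_\LL(t)=\sum_{j=1}^N\big(-\partial_{x_j}^2+V^\parallel(t,x_j)\big)+c\sum_{i<j}\delta_0(x_i-x_j),\qquad c=\frac{8\pi a\mu}{\eps^2}\int_{\R^2}\chi^4 ,
\end{equation}
where $\delta_0$ is the Dirac measure. This expectation underlies the interpretation of the quantum Newton's cradle \cite{KWW} and of the experimental tests of generalised hydrodynamics \cite{SBDD}.

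We take the mean longitudinal distance between particles as the unit of length. The cloud then has length of order $N$, and $\eps$ and $\mu$ are properties of the trap and the atoms which have nothing to do with $N$. A derivation of \eqref{HLL} from \eqref{H} should therefore be uniform in $N$.

Theorem~\ref{thm:main} gives such a derivation. It compares the reduced states of the two evolutions on a finite piece of the waveguide. If they are initially close on a somewhat longer piece, they remain close for a time that diverges as a power of
$$\delta:=\eps+\mu/\eps .$$
The coupling $c$ is arbitrary. In particular, the theorem covers the strongly correlated regimes $c\sim1$ and $c\to\infty$, which are regions 4 and 5 in the classification of Lieb, Seiringer and Yngvason \cite{LSY}. No one-body equation describes the quantum state there.

The difficulty is that the difference between the two Hamiltonians is small per unit length but extensive. One must show that errors made far away do not reach the observer. For spin systems this follows from the Lieb--Robinson bound \cite{LR}. In a continuum gas, velocities and local particle numbers are unbounded, and the interaction in \eqref{H} becomes singular in the limit. Theorem~\ref{thm:loc} provides the required locality estimate, with constants independent of $\eps$, $\mu$ and $w$. Its proof repeatedly cuts the gas at gaps between particles. It uses the conservation of particle number and the energy balance, and it does not use integrability. As a further consequence, Theorem~\ref{thm:inf} constructs the dynamics of the infinite gas at fixed $\eps$ and $\mu$.

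\medskip
The ground state energy and density in elongated traps were determined in \cite{LSY}. The result closest to ours is due to Seiringer and Yin \cite{SY}. They compare eigenvalues and eigenfunctions of \eqref{H} and \eqref{HLL} in a trap, and obtain norm resolvent convergence, hence convergence of the dynamics, at fixed $N$. Their error bounds grow with $N$. As they point out, Dirichlet--Neumann bracketing removes this dependence for thermodynamic potentials, but bracketing gives no information on time evolution.

Dynamical dimensional reduction with $N\to\infty$ has been studied for condensates, with a nonlinear Schr\"odinger equation as the limit; see Chen and Holmer \cite{CH}, von Keler and Teufel \cite{KT} and Bo{\ss}mann \cite{B1,B2}. Bo{\ss}mann and Teufel \cite{BT} derive the one-dimensional Gross--Pitaevskii equation from \eqref{H} for a cloud of length one with $\mu=\eps^2/N$, provided that $\eps$ vanishes faster than a power of $1/N$. This is region 2 of \cite{LSY}. For the mean-field limit of \eqref{HLL} itself, see \cite{Ro}.

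The construction of the dynamics of interacting continuum quantum gases at positive density is an old problem \cite[Section~6.3]{BR}. Lieb--Robinson bounds are known for continuum fermions with ultraviolet-regularised interactions \cite{GNRS,HLS} and, for suitable states, for lattice bosons \cite{FLS,KVS}. Buchholz \cite{Bu} constructs automorphisms of an algebra of bosonic observables, working sector by sector in Fock space. We are not aware of a locality estimate in the literature that is uniform in the volume for an unregularised continuum gas out of equilibrium at positive density. Classical counterparts of Theorem~\ref{thm:inf} are due to Lanford \cite{La} and to Dobrushin and Fritz \cite{DF}.

Several ingredients of the proof have a history. Gaps were used to decouple a classical one-dimensional gas by Sinai \cite{Si}. Our cut is a partition of unity in configuration space, as in the IMS formula \cite{CFKS}, combined with Fock space localisation \cite{DG,Le}. The comparison for few particles uses Jastrow-type trial functions, following \cite{Dy,LSY,SY}.

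\medskip\noindent{\bf Notation.} We write $A\ls B$ if $A\le CB$. Unless stated otherwise, $C$ depends only on $w$, $V^\perp$ and $V^\parallel$. The symbols $\nabla$ and $\Delta$, applied to many-body functions, refer to the longitudinal variables $X=(x_1,\dots,x_N)$, and $\nabla_Z$ is the gradient in all variables. The trace norm is $\norm\cdot_{\rm tr}$. We fix an even function $u\in C_c^\infty((-2,2))$ with $0\le u\le1$ and $u=1$ on $[-1,1]$.

\section{Main results}
Let $\eps,\mu\in(0,1]$. We make the following assumptions.
\begin{itemize}
\item[A1] \emph{Interaction.} The function $w:\R^3\to[0,\infty]$ is measurable and radial, vanishes for $|z|>1$, and does not vanish almost everywhere.
\item[A2] \emph{Confining potential.} $V^\perp$ is locally bounded and bounded below. The bottom $E_0$ of the spectrum of $-\Delta_y+V^\perp$ is an isolated simple eigenvalue. Its real normalised eigenfunction $\chi$ and the gradient of $\chi$ are bounded.
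\item[A3] \emph{External field.} $V^\parallel\in C^1(\R;L^\infty(\R))$, and $V^\parallel$ and $\partial_tV^\parallel$ are bounded. After adding a constant, $V^\parallel\ge0$.
\end{itemize}

Both Hamiltonians are defined by their quadratic forms, on the maximal form domains, in the respective bosonic Fock spaces $\F$. We denote the forms of \eqref{H} and \eqref{HLL} without the external field by $\h$ and $\hl$, and call their values the \emph{energy}. Both are non-negative. If $w$ has a hard core, the propagator acts on the closure of the form domain, and we extend it by zero.

A \emph{state} $\Gamma$ is a density matrix on $\F$ that commutes with the number operator $\N$ and has finite mean particle number and energy. Every normalised $N$-particle wave function of finite energy defines a state. We write $\Gamma(t)$ for the evolved state, and $\lr\cdot_\Gamma$ and $\PP_\Gamma$ for expectations and probabilities. One-dimensional states are regarded as states in the three-dimensional Fock space by means of the isometry
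\begin{equation}\label{embed}
\psi(X)\mapsto\psi(X)\prod_j\chi^\eps(y_j),\qquad\chi^\eps(y)=\eps^{-1}\chi(y/\eps).
\end{equation}
Their evolution and their energy always refer to \eqref{HLL}.

\begin{definition}
Let $\xi\in\R$ and $R>0$. Fock space is the tensor product of the Fock spaces over $\{|x-\xi|<R\}$ and over its complement.
\begin{enumerate}
\item[(a)] $\A_{\xi,R}$ is the algebra of bounded, number-preserving operators on the first factor. The trace distance of the reduced states on that factor is
$$\norm{\Gamma-\Gamma'}_{\xi,R}=\sup\big\{|\Tr(\Gamma-\Gamma')A|:\ A=A^*\in\A_{\xi,R},\ \norm A\le1\big\}.$$
\item[(b)] $\N_{\xi,R}$ is the number of particles with $|x_j-\xi|<R$. The local energy $\e_{\xi,R}(\Gamma)$ is obtained from the energy by keeping only the longitudinal kinetic energy and transverse excitation energy of these particles, and the interactions among them. It is the Neumann form of the region, evaluated in the reduced state.
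\item[(c)] We set
$$\M_{\xi,R}=\sup_{\rho\ge R}\frac{\N_{\xi,\rho}}\rho,\qquad\E_{\xi,R}(\Gamma)=\sup_{\rho\ge R}\frac{\e_{\xi,\rho}(\Gamma)}\rho,\qquad D_\xi(\Gamma)=\big\langle\M_{\xi,1}^{1/2}\big\rangle_\Gamma+\E_{\xi,1}(\Gamma)^{1/2}.$$
\end{enumerate}
The index $\xi$ is omitted if $\xi=0$.
\end{definition}

The quantity $D_\xi$ involves only densities. Indeed, $\M$ and $\E$ are bounded by Hardy--Littlewood maximal functions of the particle and energy distributions. The weak-type maximal inequality and Jensen's inequality give, for every interval $I$ of length $L$,
\begin{equation}\label{maximal}
\frac1L\int_ID_\xi(\Gamma)\dd\xi\ls\Big(\frac{S(\Gamma)}L\Big)^{1/2},\qquad S(\Gamma):=\lr\N_\Gamma+\text{energy of }\Gamma .
\end{equation}

\begin{thm}[Lieb--Liniger dynamics]\label{thm:main}
Assume A1--A3. There are a universal $\kappa>0$ and a constant $C$, depending only on $w$, $V^\perp$ and $V^\parallel$, such that the following holds for all $\eps,\mu\in(0,1]$.
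\begin{enumerate}
\item[(a)] Let $\Gamma$ be a three-dimensional state and $\gamma$ a one-dimensional state. For $\xi\in\R$ and $1\le R\le\delta^{-1/48}$,
\begin{equation}\label{main:a}
\sup_{|t|\le R^{1/256}}\norm{\Gamma(t)-\gamma(t)}_{\xi,R/2}\le\norm{\Gamma-\gamma}_{\xi,2R}+C\big(1+D_\xi(\Gamma)+D_\xi(\gamma)\big)R^{-1/1024}.
\end{equation}
\item[(b)] Let $I$ be an interval of any length $L$, and let $\Lambda_0\ge1$. For every three-dimensional state $\Gamma$ with $S(\Gamma)\le\Lambda_0L$ there is a one-dimensional state $\gamma$ with $S(\gamma)\le C\Lambda_0L$ and
\begin{equation}\label{main:b}
\frac1L\int_I\ \sup_{|t|\le\delta^{-\kappa}}\norm{\Gamma(t)-\gamma(t)}_{\xi,\delta^{-\kappa}}\dd\xi\le C\Lambda_0\,\delta^\kappa .
\end{equation}
Conversely, for every one-dimensional $\gamma$ with $S(\gamma)\le\Lambda_0L$ there is a three-dimensional $\Gamma$ with $S(\Gamma)\le C\Lambda_0L$ that satisfies \eqref{main:b}.
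\end{enumerate}
\end{thm}

To state the locality estimate, we need a way of removing the distant part of the gas.

\begin{definition}\label{def:trunc}
For a function $0\le v\le1$ of $x$, the second quantisation of $\varphi\mapsto(v\varphi,\sqrt{1-v^2}\,\varphi)$ is an isometry $\F\to\F\otimes\F$. The \emph{localisation} of $\Gamma$ by $v$ is obtained by applying this isometry and tracing out the second factor \cite{DG,Le}. For $v=u(\cdot/R)$ we denote it by $\Gamma^R$, and its evolution by $\Gamma^R(t)$.
\end{definition}

We treat three cases together. In each case $\Lambda_*$ limits the admissible density, and $c_0>0$ is a universal constant.
\begin{itemize}
\item[(I)] The Hamiltonian \eqref{HLL} with any $c\ge0$, and $\Lambda_*=\infty$.
\item[(II)] The Hamiltonian \eqref{H}, and $\Lambda_*=c_0/\mu$, where $\mu<c_0$.
\item[(III)] The Hamiltonian \eqref{H} with Lipschitz continuous $w$, and $\Lambda_*=\infty$.
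\end{itemize}

\begin{thm}[Locality]\label{thm:loc}
Assume A1--A3. Let $R,T\ge1$ and $1\le\Lambda<\Lambda_*$. Every state with $\E_R(\Gamma)\le\Lambda T$ satisfies
\begin{equation}\label{loc}
\sup_{|t|\le T}\norm{\Gamma(t)-\Gamma^R(t)}_{R/2}\le C(\Lambda T)^4R^{-1/16}+4\,\PP_\Gamma(\M_R>\Lambda)^{1/2}.
\end{equation}
In cases (I) and (II), $C$ depends only on the bounds in A3. In case (III) it also depends on $w$, $V^\perp$, $\eps$ and $\mu$.
\end{thm}

An \emph{infinite state} $\omega$ is a family of number-preserving density matrices on the Fock spaces over $\{|x|<R\}$, $R>0$, which is compatible under partial traces. It determines the distribution of the particle positions, the local energies and the localisations $\omega^R$. \emph{Local convergence} means convergence in $\norm\cdot_l$ for every $l$.

\begin{thm}[The infinite gas]\label{thm:inf}
Assume A1--A3, and consider one of the cases (I)--(III) with fixed parameters. Let $\omega$ be an infinite state with
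$$\sup_{R\ge1}\frac{\lr{\N_R}_\omega+\e_R(\omega)}R<\infty,\qquad\limsup_{R\to\infty}\frac{\N_R}R<\Lambda_*\quad\text{almost surely}.$$
Then $\omega^R(t)$ converges locally to an infinite state $\omega(t)$ as $R\to\infty$, uniformly for bounded $t$.

If $V^\parallel=0$, then in cases (I) and (III) the maps $\omega\mapsto\omega(t)$ form a one-parameter group on the set of all translation invariant states with finite particle density and finite energy density.
\end{thm}

\begin{remark}
\begin{enumerate}
\item[(a)] The particle number does not appear in Theorem~\ref{thm:main}. For an $N$-particle state of energy $O(N)$, take $L=N$. The limits $N\to\infty$ and $\delta\to0$ can then be taken in either order, or jointly at any rate. The state $\gamma$ in part (b) is explicit: one divides the gas into long blocks and projects each block onto the transverse ground state.
\item[(b)] The theorem concerns all bounded local observables at the scale of the interparticle distance, for example the full counting statistics of an interval. It does not contain the result of \cite{BT}, which concerns coherence across the whole cloud at very weak coupling.
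\item[(c)] Transverse excitations are expected to break integrability eventually \cite{MSS}. By \eqref{main:b}, no deviation from the integrable dynamics appears in a positive fraction of the gas before time $\delta^{-\kappa}$, however long the gas is. The exponents are small and we have not optimised them. Olshanii's correction to $c$ \cite{Ol} has relative size $\mu/\eps$ and is not resolved.
\item[(d)] Since $\Gamma^R$ depends only on the reduced state on $\{|x|<2R\}$, Theorem~\ref{thm:loc} bounds the influence of everything outside that region. The resulting light cone is polynomial rather than linear. For hard spheres we need the linear density to be small compared with $1/\mu$. For Lipschitz interactions there is no restriction on the density. The proof does not apply to gases that are infinite in two or three directions.
\end{enumerate}
\end{remark}

\section{Proofs of the main theorems}\label{sec:proof}
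We call $\Gamma$ \emph{$(n,T)$-bounded} if it is a positive operator of trace at most one that commutes with $\N$, is supported in $\{\N\le n\}$ and has energy at most $nT$. The central statement concerns a gas whose particle number and energy are comparable to the length across which information has to travel.

\begin{prop}\label{prop:finite}
There is a universal $c_1>0$ with the following property. Let $R,T,\Lambda\ge1$ and $|t|\le T$, and in case (II) let $\mu\Lambda\le c_1$. For every self-adjoint $A\in\A_{R/2}$ with $\norm A\le1$ there is $B\in\A_R$ such that
$$|\Tr\Gamma(t)A-\Tr\Gamma B|\le C(\Lambda T)^4R^{-1/16}$$
for all $(\Lambda R,T)$-bounded $\Gamma$. The constant has the same dependence as in Theorem~\ref{thm:loc}.
\end{prop}

The idea is as follows. A stretch of bounded density contains gaps longer than the range of the interaction. We cut the gas at such a gap and let the two parts evolve independently for a short time $\tau$. Since the cut lies in a gap, the change in the generator does not involve the interaction. It is a first-order differential operator. Its contribution of order $\tau$ is a multiplication operator located at the cut, and this commutes with any observable further inside. Hence the error is of order $\tau^2$. We use $M$ time steps and a fresh cut for each, and the total error vanishes as $M\to\infty$.

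We have no bound on the energy near a given point at later times. The position of the cut is therefore averaged, so that a bound on the total energy suffices.

\medskip
The other two propositions compare the models for a moderate number of particles. Let $P$ be the projection onto the range of \eqref{embed}, and $Q=1-P$. The spectral gap in A2 gives
\begin{equation}\label{gap}
\norm{Q\Psi}^2\ls\eps^2\h(\Psi).
\end{equation}

\begin{prop}\label{prop:form}
Let $\sigma=(\mu/\eps)^{1/3}$, and let $n\ge1$ be such that $n^4\sigma$ is sufficiently small. There is a symmetric function $0\le F\le1$ of the particle positions such that, on $\{\N\le n\}$, all $\Psi$ and $\psi$ in the respective form domains satisfy
\begin{gather}
\norm{(1-F)\psi}\ls n^4\sigma\norm\psi,\qquad\h(F\psi)\le4\,\hl(\psi),\qquad\hl(P\Psi)\le9\,\h(\Psi),\label{form:1}\\
|\h(\Psi,F\psi)-\hl(P\Psi,\psi)|\ls n^4\sigma\,\h(\Psi)^{1/2}\,\hl(\psi)^{1/2}.\label{form:2}
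\end{gather}
\end{prop}

\begin{prop}\label{prop:few}
Let $n,T\ge1$, let $\Gamma$ be three-dimensional and $(n,T)$-bounded, and let $U_\LL(t)$ be the propagator of \eqref{HLL} from time $0$ to time $t$. For $|t|\le T$,
$$\norm{\Gamma(t)-U_\LL(t)P\Gamma PU_\LL(t)^*}_{\rm tr}\ls n^{5/2}\,T\,\delta^{1/12}.$$
\end{prop}

We will use the following standard properties of localisation \cite{Le}. It is completely positive and trace preserving, and it commutes with \eqref{embed}. It multiplies the $k$-particle density matrices on both sides by $v^{\otimes k}$. On the distribution of positions, it acts by keeping each particle independently with probability $v^2$. Consequently $\Gamma^R=\Gamma$ on $\A_R$, $\Gamma^R\to\Gamma$ in trace norm as $R\to\infty$, and, for $R\ge1$,
\begin{equation}\label{trunc}
\norm{\Gamma^R-\Gamma'^R}_{\rm tr}\le\norm{\Gamma-\Gamma'}_{2R},\qquad\e_\rho(\Gamma^R)\le2\e_{\rho'}(\Gamma)+C\lr{\N_{\rho'}}_\Gamma,\quad\rho'=\min\{\rho,2R\}.
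\end{equation}

\begin{lem}\label{lem:cutoff}
Let $R,T,\Lambda\ge1$ and $\E_R(\Gamma)\le\Lambda T$. There is an operator $\hat\Gamma\ge0$ with
$$\norm{\Gamma-\hat\Gamma}_{\rm tr}\le2\,\PP_\Gamma(\M_R>\Lambda)^{1/2}$$
such that $\hat\Gamma^\rho$ is $(C\Lambda\rho,T)$-bounded for every $\rho\ge R$. Here $C$ is universal.
\end{lem}

\begin{proof}
Put $m(X)=\sup_{\rho\ge R}\big(\rho^{-1}\sum_iu(x_i/\rho)^2\big)^{1/2}$, so that $\M_R\le m^2\le2\M_R$. As a supremum of Euclidean norms of uniformly Lipschitz maps, $m$ satisfies $|\nabla m|\le C$. The function $\Theta=u(m/\sqrt{2\Lambda})$ equals one where $\M_R\le\Lambda$, and $\M_R\le8\Lambda$ on its support. Thus $\hat\Gamma=\Theta\Gamma\Theta$ satisfies the trace norm bound. For $\rho\ge R$ it has $\N_\rho\le8\Lambda\rho$ and $\e_\rho(\hat\Gamma)\le2\Lambda T\rho+C$. Now apply \eqref{trunc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
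Let $\rho\ge R$. The operators $\hat\Gamma^\rho$ and $\hat\Gamma^{2\rho}$ agree on $\A_\rho$, and both are $(2C\Lambda\rho,T)$-bounded. We apply Proposition~\ref{prop:finite} with parameters $\rho$, $T$ and $2C\Lambda$. In case (II) this is allowed if $c_0=c_1/(2C)$. The same operator $B$ serves for both, so
$$\norm{\hat\Gamma^{2\rho}(t)-\hat\Gamma^\rho(t)}_{R/2}\ls(\Lambda T)^4\rho^{-1/16}.$$
Summing over $\rho=R,2R,4R,\dots$ bounds $\norm{\hat\Gamma(t)-\hat\Gamma^R(t)}_{R/2}$. Replacing $\hat\Gamma$ by $\Gamma$ in both terms gives \eqref{loc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) We may take $\xi=0$ and assume that $R$ is large. Choose $\Lambda=T=R^{1/256}$. Then $\mu\Lambda<c_0$, because $\mu\le\delta\le R^{-48}$. Write $D=1+D_0(\Gamma)+D_0(\gamma)$. If $D^2>\Lambda$, the claim is trivial. Otherwise Theorem~\ref{thm:loc} applies to both states. Markov's inequality gives $\PP(\M_R>\Lambda)^{1/2}\le D\Lambda^{-1/4}$ for both. Hence
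$$\norm{\Gamma(t)-\gamma(t)}_{R/2}\le\norm{\Gamma^R(t)-\gamma^R(t)}_{\rm tr}+CR^{-1/32}+CD\Lambda^{-1/4}.$$
Lemma~\ref{lem:cutoff} and Proposition~\ref{prop:few}, applied to $\hat\Gamma^R$, give
$$\norm{\Gamma^R(t)-U_\LL(t)P\Gamma^RPU_\LL(t)^*}_{\rm tr}\ls D\Lambda^{-1/4}+(\Lambda R)^{5/2}TR^{-4}.$$
Finally, $P\gamma^RP=\gamma^R$, so $\norm{P\Gamma^RP-\gamma^R}_{\rm tr}\le\norm{\Gamma-\gamma}_{2R}$ by \eqref{trunc}. This proves \eqref{main:a}.

(b) We may assume that $R:=\delta^{-1/48}$ is large. Divide $\R$ into blocks of length $R^2$. By averaging over translations of the grid, we can arrange that the points of $I$ within distance $3R$ of an endpoint of a block have measure at most $6L/R$.

For each block $b$ that meets $I$, choose a smooth function $0\le v_b\le1$ with $|v_b'|\le2$. It vanishes within distance one of the complement of $b$, and equals one at distance at least two from that complement. Let $\Gamma_b$ be the localisation of $\Gamma$ by $v_b$. As in \eqref{trunc}, $\sum_bS(\Gamma_b)\ls\Lambda_0L$.

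Put $\Pi=\one(\N\le R^3)$. Proposition~\ref{prop:form} applies with $n=R^3$, since $n^4\sigma\le R^{-4}$. Let $\gamma_b$ be $P\Pi\Gamma_b\Pi P$ plus the multiple of the vacuum that makes the trace one. By \eqref{gap} and \eqref{form:1},
$$S(\gamma_b)\le9S(\Gamma_b),\qquad\norm{\Gamma_b-\gamma_b}_{\rm tr}\ls R^{-3}S(\Gamma_b)+\eps S(\Gamma_b)^{1/2}\ls R^{-3}\big(1+S(\Gamma_b)\big).$$
Let $\gamma$ be the tensor product of the $\gamma_b$, with the vacuum in all other blocks. The energies add, because there are no particles near the ends of the blocks. If $\xi\in b$ has distance at least $3R$ from the ends, then $\norm{\Gamma-\gamma}_{\xi,2R}\le\norm{\Gamma_b-\gamma_b}_{\rm tr}$. Therefore
$$\frac1L\int_I\norm{\Gamma-\gamma}_{\xi,2R}\dd\xi\ls\frac{\Lambda_0}R .$$
Integrating \eqref{main:a} and using \eqref{maximal} gives \eqref{main:b} with $\kappa=1/(48\cdot1024)$.

For the converse, let $\gamma_b$ be the localisations of $\gamma$, and let $\Gamma_b$ be $F\Pi\gamma_b\Pi F$ plus a multiple of the vacuum. By \eqref{form:1}, the same estimates hold with the roles exchanged. Different blocks do not interact, since $\mu\le1$.
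\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Let $R'\ge2R$. Then $(\omega^{R'})^R=\omega^R$. By \eqref{trunc}, $\E_1(\omega^{R'})$ is bounded uniformly in $R'$. Moreover, localisation does not increase $\PP(\M_R>\Lambda)$. For all sufficiently large $T$, Theorem~\ref{thm:loc} therefore gives
$$\limsup_{R\to\infty}\ \sup_{R'\ge2R}\ \sup_{|t|\le T}\norm{\omega^{R'}(t)-\omega^R(t)}_{R/2}\le4\,\PP_\omega\Big(\limsup_{\rho\to\infty}\frac{\N_\rho}\rho\ge\Lambda\Big)^{1/2}.$$
The right-hand side vanishes as $\Lambda\uparrow\Lambda_*$. This proves convergence.

Now let $\Lambda_*=\infty$. Suppose that states $\Gamma_k$ converge locally to $\omega$ and that $\sup_kD_0(\Gamma_k)<\infty$. By \eqref{loc}, $\norm{\Gamma_k(t)-\Gamma_k^R(t)}_l\to0$ as $R\to\infty$, uniformly in $k$. Also $\Gamma_k^R\to\omega^R$ for each $R$. Hence
\begin{equation}\label{cont}
\Gamma_k(t)\to\omega(t)\quad\text{locally}.
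\end{equation}

Let $V^\parallel=0$ and let $\omega$ be translation invariant with finite densities. It satisfies the hypotheses by the ergodic theorem. Let $\Gamma_k$ be the average of the translates of $\omega^k$ by $\xi\in[-k/2,k/2]$. Then $\Gamma_k\to\omega$ locally. The quantity $S(\omega^k(t))$ is conserved and is $O(k)$. Because of the averaging, $\lr{\N_\rho}+\e_\rho=O(\rho)$ in the state $\Gamma_k(t)$, uniformly in $k$ and $t$. Together with \eqref{maximal}, this shows that $D_0(\Gamma_k(t))$ is uniformly bounded.

By \eqref{cont}, $\omega(t)$ is the local limit of $\Gamma_k(t)$. It is translation invariant, since a shift by $\xi$ changes $\Gamma_k(t)$ by at most $2|\xi|/k$ in trace norm. Its densities are finite by lower semicontinuity of closed non-negative forms. A second application of \eqref{cont} gives $\omega(t)(s)=\lim_k\Gamma_k(t+s)=\omega(t+s)$.
\end{proof}

\section{Proofs of the propositions}
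\subsection{Preliminaries}
We write $\Gamma=\sum_\alpha|\psi_\alpha\rangle\langle\psi_\alpha|$, where each $\psi_\alpha$ has a definite particle number, and regard $\psi=(\psi_\alpha)$ as one vector of norm at most one. Inner products and forms include the sum over $\alpha$.

In Sections 4.1--4.3 we treat cases (I)--(III) together. There $\h$ also stands for $\hl$, and constants have the dependence stated in Theorem~\ref{thm:loc}. Let $\h_s\ge\h$ be the form including the external field at time $s$, and let $U(s',s)$ be the propagator. A solution $\psi_s$ with at most $n$ particles satisfies
\begin{equation}\label{energy}
\Big|\frac{\mathrm d}{\mathrm ds}\h_s(\psi_s)\Big|\ls n\norm{\psi_s}^2 .
\end{equation}

\begin{lem}\label{lem:duhamel}
Let $\tilde\h_s$ be a second family of closed non-negative forms, whose time dependence is a bounded $C^1$ perturbation, and let $\tilde U$ be its propagator. Let $J$ be a bounded operator such that $J$ and $J^*$ are bounded between the form domains. Suppose that
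\begin{equation}\label{defect}
\tilde\h_s(\Xi,J\psi)-\h_s(J^*\Xi,\psi)=\lr{\Xi,K\psi},
\end{equation}
where $K$ is bounded from the form domain of $\h$ to the second Hilbert space. Then every solution of finite energy satisfies
\begin{equation}\label{duhamel}
J\psi_{s_1}-\tilde U(s_1,s_0)J\psi_{s_0}=\ii\int_{s_0}^{s_1}\tilde U(s_1,s)K\psi_s\dd s .
\end{equation}
If $\tilde\h_s=\h_s$ and $J$ is multiplication by a real symmetric function $m(X)$ with two bounded derivatives, possibly Hilbert space valued, then \eqref{defect} holds with $K=-2\nabla m\cdot\nabla-\Delta m$.
\end{lem}

\begin{proof}
If $\Xi_s$ is a finite energy solution of the second evolution, then $\frac{\mathrm d}{\mathrm ds}\lr{\Xi_s,J\psi_s}=\ii\lr{\Xi_s,K\psi_s}$. Integration gives \eqref{duhamel}. For a multiplication operator, all terms of \eqref{defect} cancel except the longitudinal kinetic energy, and one integrates by parts.
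\end{proof}

\subsection{Cutting the gas at a gap}
In proving Proposition~\ref{prop:finite} we may assume that $R$ is large and $(\Lambda T)^4\le R^{1/16}$; otherwise $B=0$ will do. Put
$$M=\lceil R^{1/4}\rceil,\qquad\ell=\frac R{8M},\qquad g=\frac{c_1}\Lambda .$$
The operators below are defined on all of Fock space. All estimates on their derivatives and energies are made on $\{\N\le\Lambda R\}$.

Divide $[R/2,R]$ into $4M$ intervals of length $\ell$, called \emph{windows}. Fix a window $\W=[r_-,r_+]$ with centre $r_*$. Particle $i$ is \emph{in} $\W$ if $|x_i|\in\W$. For a vector $p=(p_i)$ we denote by $p_\W$ the components that belong to these particles. Define
$$\varrho(X)=\frac1{\Lambda\ell}\sum_iu\Big(\frac{4(|x_i|-r_*)}\ell\Big),\qquad\theta=u(\varrho/6).$$
Since $\ell$ is of order $R^{3/4}$ and there are at most $\Lambda R$ particles,
\begin{equation}\label{slow}
|\nabla\varrho|+|\Delta\varrho|\ls R^{-1}.
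\end{equation}

\begin{lem}\label{lem:partition}
If $c_1$ is sufficiently small, there are smooth symmetric functions $j_r(X)\ge0$, $r\in\W$, which depend only on the particles in $\W$ and have the following properties.
\begin{enumerate}
\item[(a)] $\int j_r^2\dd r=\theta^2$ and $j_r\ls\ell^{-1/2}$.
\item[(b)] On the support of $j_r$, no particle satisfies $\big||x_i|-r\big|\le g$, and at most $1/g$ particles satisfy $\big||x_i|-r\big|\le1$.
\item[(c)] With norms taken in $L^2(\mathrm dr)$ at fixed $X$, and $\partial_p=p\cdot\nabla$,
\begin{equation}\label{tame}
\norm j\ls1,\quad\norm{\nabla j}\ls\Lambda,\quad\norm{\Delta j}\ls\Lambda^2,\quad\norm{\partial_pj}+\Lambda^{-1}\norm{\partial_p\nabla j}\ls\sqrt{\Lambda/\ell}\;|p_\W| .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let
$$\beta(x)=u(x/g)^4+g\,u(x)^4,\qquad\tilde\beta(x)=\one(|x|<2g)+g\,\one(|x|<2).$$
Then $\beta\le\tilde\beta\le2$, $\int\tilde\beta=8g$, and $g|\beta'|+g^2|\beta''|\ls(\beta\tilde\beta)^{1/2}$. Let $\zeta(r)$ be the $L^2$-normalised positive multiple of $u(16(r-r_*)/\ell)$, and put
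$$\Sigma_r=\sum_i\beta(|x_i|-r),\qquad k_r=\zeta(r)\,u(4\Sigma_r).$$
Only particles in the middle half of $\W$ affect $k$. On $\{\varrho<12\}$ there are at most $12\Lambda\ell$ of them. Writing $\tilde\beta_i=\tilde\beta(|x_i|-r)$, we obtain on this set
\begin{equation}\label{count}
\int\zeta^2\sum_i\tilde\beta_i\dd r\ls g\Lambda=c_1,\qquad\int\zeta^2\sum_i\tilde\beta_i|p_i|^2\dd r\ls\frac g\ell\,|p_\W|^2,
\end{equation}
with constants independent of $c_1$. Now $u(4\Sigma_r)=1$ unless $\Sigma_r>1/4$. By Markov's inequality and \eqref{count}, we can fix $c_1$ so that $\norm k^2\ge1/2$ on $\{\varrho<12\}$. We define $j_r=\theta k_r/\norm k$ on this set and $j_r=0$ elsewhere. Part (a) is clear. Part (b) holds because $\Sigma_r\le1/2$ on the support of $k_r$.

Where $\Sigma_r\le1/2$, the Cauchy--Schwarz inequality gives
$$|\nabla\Sigma_r|\ls\Lambda,\qquad|\Delta\Sigma_r|^2\ls\Lambda^4\sum_i\tilde\beta_i,\qquad|\partial_p\Sigma_r|^2+\Lambda^{-2}|\partial_p\nabla\Sigma_r|^2\ls\Lambda^2\sum_i\tilde\beta_i|p_i|^2 .$$
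By \eqref{count}, $k$ satisfies the bounds \eqref{tame} on $\{\varrho<12\}$. So does the scalar function $\theta$, by \eqref{slow} and $|\partial_p\nabla\varrho|\ls\ell^{-3}|p_\W|$. These bounds are preserved under composition with a map that has two bounded derivatives. The map $(\theta,k)\mapsto\theta k/\norm k$ is of this kind for $0\le\theta\le1$ and $1/2\le\norm k^2\le1$. This proves (c).
\end{proof}

The factorisation of Fock space over $\{|x|<r\}$ and $\{|x|>r\}$ defines an isometry $\iota_r:\F\to\F\otimes\F$, which puts the inner particles into the first copy and the outer particles into the second. We define the \emph{cut in $\W$} by
$$J:\F\to L^2(\mathrm dr;\F\otimes\F),\qquad(J\psi)(r)=\iota_r(j_r\psi).$$
On the target space we use the form $\tilde\h_s$ of $H(s)\otimes1+1\otimes H(s)$, with propagator $\tilde U=U\otimes U$. Each copy thus evolves in the whole waveguide, and the copies do not interact.

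The interaction removed by the cut is
$$W_r=\sum_{|x_i|<r<|x_k|}w_\mu(z_i-z_k),$$
or its analogue for \eqref{HLL}. In cases (I) and (II), $W_r$ vanishes on the support of $j_r$, by Lemma~\ref{lem:partition}(b) and $\mu\le g$. In case (III), the same lemma gives on that support
\begin{equation}\label{cross}
0\le W_r\ls\Lambda^2,\qquad|\nabla_{z_i}W_r|\ls\Lambda\,\one\big(\big||x_i|-r\big|\le1\big).
\end{equation}
For $\lambda\ge0$ we write $\norm\psi_{(s)}^2=\h_s(\psi)+\lambda\norm\psi^2$, and likewise on the target space.

\begin{lem}\label{lem:cut}
\begin{enumerate}
\item[(a)] $J^*J=\theta^2$. If $A\in\A_{r_-}$, then $(A\otimes1)J=JA$. If $A$ is any bounded number-preserving operator on $\F$, then $J^*(A\otimes1)J\in\A_{r_+}$.
\item[(b)] $\norm{J\psi}_{(s)}\le\norm\psi_{(s)}+C\Lambda\norm\psi$ and $\norm{J^*\Xi}_{(s)}\le\norm\Xi_{(s)}+C\Lambda\norm\Xi$.
\item[(c)] The identity \eqref{defect} holds with an operator $K$ that satisfies
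\begin{equation}\label{Kbound}
\norm{K\psi}\ls\Lambda^2\norm\psi+\sqrt{\Lambda/\ell}\;\norm{(\nabla\psi)_\W}.
\end{equation}
\item[(d)] We have $J^*K=\V-\nabla\theta^2\cdot\nabla-\frac12\Delta\theta^2$. Here $\V$ is a bounded real function of the particles in $\W$, and $|\nabla_Z\V|\ls\Lambda^{5/2}\ell^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first two claims follow from Lemma~\ref{lem:partition}(a) and the fact that $j_r$ commutes with $\A_{r_-}$. For the third, write
$$J^*(A\otimes1)J=\int j_r\,\iota_r^*(A\otimes1)\iota_r\,j_r\dd r .$$
The operator $\iota_r^*(A\otimes1)\iota_r$ is the compression of $A$ to the Fock space over $\{|x|<r\}$, tensored with the identity. It belongs to $\A_r$, and $j_r\in\A_{r_+}$.

(b) On the support of $j_r$ no particle is near the cut. There $\iota_r$ only sorts the variables into two groups, and the integrands of $\h_s$ and $\tilde\h_s$ differ by $W_r$. For fixed $X$, the transverse and potential terms define a non-negative form in the $y$-variables, and $j_r(X)$ is a scalar. In case (I), the interaction is the integral of $|\psi|^2$ against a positive surface measure.

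The terms in which a derivative falls on $j$ contribute at most $C\Lambda\norm\psi$ and $C\Lambda\norm\Xi$, by \eqref{tame}. The remaining terms for $J\psi$ are bounded by $\norm\psi_{(s)}$, since $\int j_r^2\dd r\le1$ and $W_r\ge0$. For $J^*\Xi=\int j_r\iota_r^*\Xi(r)\dd r$, we apply the Cauchy--Schwarz inequality in $r$ at each $X$. By \eqref{cross}, the remaining terms are bounded by $(\norm\Xi_{(s)}^2+C\Lambda^2\norm\Xi^2)^{1/2}$.

(c) The same identification and an integration by parts give \eqref{defect} with
$$(K\psi)(r)=-\iota_r\big(2\nabla j_r\cdot\nabla\psi+(\Delta j_r)\psi+W_rj_r\psi\big).$$
There are no boundary terms, by Lemma~\ref{lem:partition}(b). To obtain \eqref{Kbound}, use \eqref{tame} pointwise with $p=\nabla\psi$, together with \eqref{cross}.

(d) Differentiating $\int j_r^2\dd r=\theta^2$ once and twice yields the formula, with
$$\V=\int\big(|\nabla j_r|^2-W_rj_r^2\big)\dd r .$$
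The derivative of the first term in a direction $p$ is at most $2\norm{\nabla j}\norm{\partial_p\nabla j}\ls\Lambda^{5/2}\ell^{-1/2}|p|$. The second term occurs only in case (III). If the derivative falls on $j_r^2$, we get the same bound. Otherwise, \eqref{cross} and Lemma~\ref{lem:partition}(a,b) give
$$\Big(\int j_r^2\,|p\cdot\nabla_ZW_r|\dd r\Big)^2\ls\frac{\Lambda^3}\ell\int\sum_i|p_i|^2\,\one\big(\big||x_i|-r\big|\le1\big)\dd r\ls\frac{\Lambda^3}\ell\,|p|^2 .\qedhere$$
\end{proof}

\subsection{Proof of Proposition~\ref{prop:finite}}
We take $t>0$; negative times are treated in the same way. Put
$$E=\Lambda TR,\qquad\lambda=M^{1/2}E,\qquad\tau=t/M,\qquad t_i=t-i\tau\quad(0\le i\le M).$$
By \eqref{energy}, a solution with at most $\Lambda R$ particles and initial energy $O(E)$ has energy $O(E)$ throughout $[0,t]$.

\medskip\noindent\emph{Step 1: Selecting windows of bounded density.}
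Let $\varrho_1,\dots,\varrho_{4M}$ be the functions $\varrho$ of the windows, numbered from the inside outwards. We measure them with unit precision. Let $q$ be the $L^2$-normalised positive multiple of $u(2\,\cdot)$, and define
$$q_m(X)=\prod_{k=1}^{4M}q(\varrho_k(X)-m_k),\qquad m\in\R^{4M}.$$
Multiplication by $q_m$ is an isometry into $L^2(\mathrm dm;\F)$ and commutes with $A$. By \eqref{slow}, the norms of $\nabla q_m$ and $\Delta q_m$ in $L^2(\mathrm dm)$ are $O(M/R)$. Let $\psi$ represent $\Gamma$, and put $\psi_s^m=U(s,0)q_m\psi$. The energy of $\psi_s^m$, integrated over $m$, is $O(E)$. Lemma~\ref{lem:duhamel} gives
\begin{equation}\label{step1}
\Big|\Tr\Gamma(t)A-\int\lr{\psi_t^m,A\psi_t^m}\dd m\Big|\ls\frac{MT\sqrt E}R .
\end{equation}

For each $m$, select the $2M$ indices with the smallest values of $m_k$, breaking ties by index. Call them $k_1<\dots<k_{2M}$. Since $\sum_k\varrho_k\le R/\ell=8M$, every configuration has at least $2M$ windows with $\varrho_k\le4$. On the support of $q_m$ we have $|\varrho_k-m_k|\le1$. Hence every selected window has $\varrho_k\le6$ there, and its function $\theta$ satisfies $(1-\theta^2)\psi_0^m=0$.

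Next choose an offset $o\in\{1,\dots,M\}$. For $0\le i\le M$, let $J_i$ be the cut in the window with index $k_{o+i}$, and let $K_i$, $\V_i$ and $\theta_i$ be the associated objects. From now on we suppress $m$ and $o$. All inner products and squared norms include $\frac1M\sum_o\int\mathrm dm$.

Lemma~\ref{lem:duhamel}, applied to multiplication by $1-\theta_i^2$, and \eqref{slow} yield
\begin{equation}\label{theta}
\norm{(1-\theta_i^2)\psi_s}\ls\frac{T\sqrt E}R,\qquad\norm{(J_i^*K_i-\V_i)\psi_s}\ls\frac{\sqrt E}R .
\end{equation}
The vector $\psi_s^m$ does not depend on $o$, and for fixed $i$ different offsets give different windows. The kinetic energy in the window of $J_i$, averaged over $o$, is therefore $O(E/M)$. By \eqref{Kbound},
\begin{equation}\label{Kpsi}
\norm{K_i\psi_s}\ls\Lambda^2+\Big(\frac{\Lambda E}{M\ell}\Big)^{1/2}\ls\Lambda^2T^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 2: The approximating observables.}
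Let $G$ be the spectral projection of $H(t)$ onto $[0,\lambda]$, and put $U_i=U(t_{i-1},t_i)$. Define
$$A_0=J_0^*(GAG\otimes1)J_0,\qquad A_i=J_i^*(U_i^*A_{i-1}U_i\otimes1)J_i\quad(1\le i\le M).$$
These are self-adjoint contractions. By Lemma~\ref{lem:cut}(a), $A_i$ is localised inside the outer edge of the window of $J_i$. In particular $A_M\in\A_R$, and
\begin{equation}\label{commute}
(A_{i-1}\otimes1)J_i=J_iA_{i-1},\qquad[A_{i-1},\V_i]=0 .
\end{equation}

We claim that, uniformly in $i$, $m$ and $o$,
\begin{equation}\label{regular}
\norm{A_i\phi}_{(t_i)}\ls\norm\phi_{(t_i)} .
\end{equation}
Indeed, $GAG$ has norm at most $\sqrt2$ with respect to $\norm\cdot_{(t)}$. If a contraction has energy norm at most $C'\ge1$, then so does its tensor product with the identity. By Lemma~\ref{lem:cut}(b), each of $J_i$ and $J_i^*$ has energy norm at most $1+C\Lambda\lambda^{-1/2}\le1+C/M$. By \eqref{energy}, each of $U_i$ and $U_i^*$ has norm at most $\exp(C\tau\Lambda R/\lambda)\le\exp(C/M)$ between the energy norms at the two times. There are $O(M)$ factors, which proves \eqref{regular}.

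Lemma~\ref{lem:cut}(b), with zero in place of $\lambda$, gives $\tilde\h_t(J_0\psi_t)\ls E$. Hence
$$\norm{((1-G)\otimes1)J_0\psi_t}\ls(E/\lambda)^{1/2}=M^{-1/4}.$$
Since $J_0^*(A\otimes1)J_0=\theta_0^2A$, we obtain from \eqref{theta}
\begin{equation}\label{step2}
|\lr{\psi_t,A\psi_t}-\lr{\psi_t,A_0\psi_t}|\ls M^{-1/4}+\frac{T\sqrt E}R .
\end{equation}

\medskip\noindent\emph{Step 3: One time step.}
Fix $i\ge1$. Write $s_0=t_i$ and $s_1=t_{i-1}$, and drop the index of $J$, $K$, $\V$ and $\theta$. Let
$$\phi_s=U(s,s_1)A_{i-1}\psi_{s_1}.$$
Then $\norm{\phi_s}\le1$, and $\h(\phi_s)\ls\lambda$ by \eqref{regular}. This solution depends on the offset, so we only use its total energy. By \eqref{Kbound},
\begin{equation}\label{Kphi}
\norm{K\phi_s}\ls\Lambda^2+(\Lambda\lambda/\ell)^{1/2}\ls\Lambda^2T^{1/2}M^{3/4}.
\end{equation}

By \eqref{duhamel} and \eqref{Kpsi},
$$\tilde U(s_1,s_0)J\psi_{s_0}=J\psi_{s_1}-\eta,\qquad\eta=\ii\int_{s_0}^{s_1}\tilde U(s_1,s)K\psi_s\dd s,\qquad\norm\eta\ls\tau\Lambda^2T^{1/2}.$$
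The expectation of $A_{i-1}\otimes1$ in this vector equals $\lr{\psi_{s_0},A_i\psi_{s_0}}$. Using \eqref{commute}, we find
\begin{equation}\label{expand}
\lr{\psi_{s_0},A_i\psi_{s_0}}=\lr{\psi_{s_1},\theta^2A_{i-1}\psi_{s_1}}-2\operatorname{Re}\lr{J\phi_{s_1},\eta}+O(\norm\eta^2).
\end{equation}

To estimate the middle term, we apply \eqref{duhamel} to $\phi$. With \eqref{Kphi}, it gives
$$\norm{\tilde U(s,s_1)J\phi_{s_1}-J\phi_s}\ls\tau\Lambda^2T^{1/2}M^{3/4}.$$
Together with \eqref{Kpsi} and \eqref{theta}, this shows that
$$\lr{J\phi_{s_1},\eta}=\ii\int_{s_0}^{s_1}\lr{\phi_s,\V\psi_s}\dd s+O\Big(\tau^2\Lambda^4TM^{3/4}+\frac{\tau\sqrt E}R\Big).$$
At $s=s_1$ the integrand equals $\lr{\psi_{s_1},A_{i-1}\V\psi_{s_1}}$. By \eqref{commute} this number is real, so it does not contribute to \eqref{expand}. Moreover, Lemma~\ref{lem:cut}(d) gives
$$\Big|\frac{\mathrm d}{\mathrm ds}\lr{\phi_s,\V\psi_s}\Big|=\big|\lr{\nabla_Z\phi_s,(\nabla_Z\V)\psi_s}-\lr{\phi_s,\nabla_Z\V\cdot\nabla_Z\psi_s}\big|\ls\Lambda^{5/2}\Big(\frac\lambda\ell\Big)^{1/2}\ls\Lambda^3T^{1/2}M^{3/4}.$$
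In cases (I) and (II), $\V$ depends only on $X$, so no transverse derivatives occur here. In case (III) we used $\norm{\nabla_Z\phi}^2\le\h(\phi)+C\eps^{-2}\Lambda R\norm\phi^2$.

We insert these estimates into \eqref{expand} and remove $\theta^2$ by \eqref{theta}. The result is
\begin{equation}\label{step3}
\big|\lr{\psi_{t_i},A_i\psi_{t_i}}-\lr{\psi_{t_{i-1}},A_{i-1}\psi_{t_{i-1}}}\big|\ls\tau^2\Lambda^4TM^{3/4}+\frac{T\sqrt E}R .
\end{equation}

\medskip\noindent\emph{Step 4: Conclusion.}
Restoring the labels, define
$$B=\frac1M\sum_{o=1}^M\int q_m\,A_M^{m,o}\,q_m\dd m .$$
This is a contraction in $\A_R$, and it does not depend on $\Gamma$. We add \eqref{step1}, \eqref{step2} and the $M$ estimates \eqref{step3}, and obtain
$$|\Tr\Gamma(t)A-\Tr\Gamma B|\ls\Lambda^4T^3M^{-1/4}+MT\Big(\frac{\Lambda T}R\Big)^{1/2}\ls(\Lambda T)^4R^{-1/16}.$$
\qed

\subsection{Microscopic structure and proof of Proposition~\ref{prop:form}}
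Let $f_0$ be the zero-energy scattering solution of $w$. It solves $(-2\Delta+w)f_0=0$ weakly, tested against $H^1$ functions of finite potential energy. It satisfies $0\le f_0\le1$, $f_0=1-a/|z|$ for $|z|\ge1$, $\int wf_0^2<\infty$ and $|\nabla f_0|\le|z|^{-1}\min\{1,a/|z|\}$; see \cite[Appendix~C]{LSSY} and \cite[Section~3]{SY}.

Put $d=\sigma\eps$. Then $\mu/d=\sigma^2$ and $cd\ls\sigma^4$. Define
$$f(z)=1-u(2|z|/d)\big(1-f_0(z/\mu)\big),\qquad F=\prod_{i<j}f_{ij},$$
where a subscript $ij$ denotes evaluation at $z_i-z_j$. Then $f=1$ for $|z|\ge d$, and $(-2\Delta+w_\mu)f=Y$. The function $Y$ is supported in $\{d/2\le|z|\le d\}$ and satisfies $|Y|\ls\mu d^{-3}$. By Gauss's theorem, $\int Y=8\pi a\mu$. Furthermore, $|z||\nabla f|\ls1$ and
\begin{equation}\label{integrals}
\int\big(|\nabla f|^2+|Y|\big)\ls\mu,\quad\int|\nabla f|\ls\mu d,\quad\int|z|^2|\nabla f|^2\ls\mu^2d,\quad\int|z|^2Y^2\ls\frac{\mu^2}d .
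\end{equation}
Let $\one_{ij}=\one(|z_i-z_j|\le d)$. We identify $\psi$ with its image under \eqref{embed}.

\begin{lem}\label{lem:elementary}
\begin{enumerate}
\item[(a)] $\int\one_{ij}\,\chi^\eps(y_j)^2\dd y_j\ls\sigma^2$, uniformly in the other variables.
\item[(b)] If $\varphi\in L^2(\R^3)$ is supported in $\{|z|\le d\}$, then
$$\norm{\varphi_{ij}\psi}^2+\eps^2\norm{\varphi_{ij}\nabla_{y_i}\psi}^2\ls\mu^{-1}\norm\varphi^2\,\hl(\psi).$$
\item[(c)] $\big\lVert|z_i-z_j|^{-1}Q\Psi\big\rVert^2\ls\h(\Psi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from $|\chi^\eps|\ls\eps^{-1}$.

For (b), let $\psi_{[x]}$ be the trace of $\psi$ on $\{x_j=x_i+x\}$. Then
\begin{equation}\label{traces}
c\norm{\psi_{[0]}}^2\le\hl(\psi),\qquad\norm{\psi_{[x]}-\psi_{[0]}}^2\le|x|\,\hl(\psi).
\end{equation}
Thus $\norm{\psi_{[x]}}^2\ls c^{-1}\hl(\psi)$ for $|x|\le d$. We bound $\chi^\eps(y_j)^2$ by $C\eps^{-2}$, integrate over $z_j-z_i$, and use $(c\eps^2)^{-1}\ls\mu^{-1}$.

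For (c), note that $Q$ commutes with the one-body terms of $\h$. Since $V^\perp$ is bounded below, $\norm{\nabla_{z_i}Q\Psi}^2\le\h(\Psi)+C\eps^{-2}\norm{Q\Psi}^2$. The claim follows from \eqref{gap} and Hardy's inequality.
\end{proof}

By part (b), $F\psi$ lies in the form domain of $\h$. Let $F^{ij}$ be the product $F$ with the factor $f_{ij}$ omitted. We start from the identity
$$\nabla_Z\overline\Psi\cdot\nabla_Z(F\psi)=\nabla_Z(F\overline\Psi)\cdot\nabla_Z\psi+\nabla_ZF\cdot\nabla_Z(\overline\Psi\psi)-2\overline\Psi\,\nabla_ZF\cdot\nabla_Z\psi .$$
In the first term we use the eigenvalue equation of $\chi^\eps$, and in the second the weak equation for each $f_{ij}$. This gives
\begin{equation}\label{identity}
\h(\Psi,F\psi)=\lr{\nabla\Psi,F\nabla\psi}+\sum_{i<j}\lr{\Psi,Y_{ij}F^{ij}\psi}+\mathcal R,
\end{equation}
where
$$|\mathcal R|\ls\sum_{i\ne j}\int|\Psi|\,|\nabla f|_{ij}\Big(|\partial_{x_i}\psi|+|\nabla_{y_i}\psi|+\sum_{k\ne i,j}|\nabla f|_{ik}|\psi|\Big).$$
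We normalise so that $\hl(\psi)\le1$ and $\h(\Psi)+\hl(P\Psi)\le1$, and split $\Psi=Q\Psi+P\Psi$ in the last two terms of \eqref{identity}.

\medskip\noindent\emph{The terms with $Q\Psi$.}
By Lemma~\ref{lem:elementary}(c), it suffices to bound the other factor after multiplying it by $|z_i-z_j|$. Lemma~\ref{lem:elementary}(a,b) and \eqref{integrals} give
\begin{gather}
\norm{\one_{ij}\partial_{x_i}\psi}+\big\lVert\one_{ij}|\nabla f|_{ik}\psi\big\rVert\ls\sigma,\label{small}\\
\big\lVert(|z||\nabla f|)_{ij}\nabla_{y_i}\psi\big\rVert^2\ls\frac{\mu d}{\eps^2}=\sigma^4,\qquad\big\lVert(|z|Y)_{ij}\psi\big\rVert^2\ls\frac\mu d=\sigma^2.\notag
\end{gather}
These terms therefore contribute $O(n^3\sigma)$.

\medskip\noindent\emph{The remainder with $P\Psi$.}
We have $\lVert|\nabla f|_{ij}P\Psi\rVert\ls1$. By \eqref{small}, each summand of the first or third type in $\mathcal R$ is $O(\sigma)$. A summand of the second type is at most
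$$\big\lVert|\nabla f|_{ij}^{1/2}P\Psi\big\rVert\,\big\lVert|\nabla f|_{ij}^{1/2}\nabla_{y_i}\psi\big\rVert\ls d/\eps=\sigma .$$

\noindent\emph{The main terms.}
Since $0\le1-F\le\sum_{i<j}\one_{ij}$, Lemma~\ref{lem:elementary}(a) gives $\norm{(1-F)P}\ls n^2\sigma$. This proves the first bound in \eqref{form:1} and allows us to replace $F$ by one in the first term of \eqref{identity}.

Every pair that occurs in $F^{ij}$ contains an index other than $i$ and $j$. Integrating first over its transverse variable, we see that replacing all the $F^{ij}$ by one costs $O(n^4\sigma^2)$.

Finally, $PY_{ij}P$ is multiplication by $\overline Y(x_i-x_j)$, where
$$\overline Y(x)=\iint Y(x,y)\,\chi^\eps(y')^2\chi^\eps(y'+y)^2\dd y'\dd y .$$
This function is supported in $[-d,d]$, and $\int|\overline Y|\ls c$. The integral over $y'$ is a Lipschitz function of $y$ with constant $O(\eps^{-3})$, so $|\int\overline Y-c|\ls\sigma c$. By \eqref{traces}, replacing $\overline Y$ by $c\delta_0$ costs $O(\sigma+\sqrt{cd})=O(\sigma)$ per pair.

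\medskip
We have shown that, with $\nu=Cn^4\sigma$,
\begin{equation}\label{pre}
|\h(\Psi,F\psi)-\hl(P\Psi,\psi)|\le\nu\big(\h(\Psi)^{1/2}+\hl(P\Psi)^{1/2}\big)\hl(\psi)^{1/2}.
\end{equation}
It remains to compare the energies. The operator $P(1-F)P$ is multiplication by a function $m(X)$ with $0\le m\ls n^2\sigma^2$, and
$$\norm{\psi\nabla m}\ls\sum_{i<j}\norm{P\one_{ij}}\,\big\lVert|\nabla f|_{ij}\psi\big\rVert\ls n^2\sigma\,\hl(\psi)^{1/2}.$$
After increasing $C$, this gives $\hl(\psi-PF\psi)\le\nu^2\hl(\psi)$.

Assume $\nu\le1/4$. Taking $\Psi=F\psi$ in \eqref{pre} yields $\h(F\psi)\le4\hl(\psi)$. Taking $\psi=P\Psi$ then yields
$$\hl(P\Psi)^{1/2}\le(2+\nu)\h(\Psi)^{1/2}+\nu\,\hl(P\Psi)^{1/2}.$$
Here $\hl(P\Psi)$ is finite, because $P\Psi\in H^1$. Hence $\hl(P\Psi)\le9\h(\Psi)$, and \eqref{pre} becomes \eqref{form:2}.\qed

\subsection{Proof of Proposition~\ref{prop:few}}
We may assume that $n^4\sigma$ is small, since otherwise the claim is trivial. Let $\Psi_0$ represent $\Gamma$, and let $\Psi_t$ be its evolution. Put
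$$\lambda=\sigma^{-1/2},\qquad\psi_0=\one(H_\LL(0)\le\lambda)P\Psi_0,\qquad\psi_t=U_\LL(t)\psi_0 .$$
By \eqref{form:1} and \eqref{energy}, both solutions have energy $O(nT)$ for $|t|\le T$. With \eqref{gap},
$$\norm{\Psi_0-\psi_0}^2+\norm{P\Psi_0-\psi_0}^2\ls nT(\eps^2+\lambda^{-1}).$$
Let $H_\LL^0$ be \eqref{HLL} without the external field. Differentiating the Schr\"odinger equation in time and using A3 gives $\norm{H_\LL^0\psi_t}\ls\lambda+nT$.

The external field commutes with $F$. Therefore
$$\frac{\mathrm d}{\mathrm dt}\lr{\Psi_t,F\psi_t}=\ii\big(\h(\Psi_t,F\psi_t)-\hl(P\Psi_t,\psi_t)\big)+\ii\lr{\Psi_t,(1-F)H_\LL^0\psi_t}.$$
By Proposition~\ref{prop:form}, the right-hand side is $O(n^4\sigma(nT+\lambda))$, and $\lr{\Psi_t,F\psi_t}$ differs from $\lr{\Psi_t,\psi_t}$ by $O(n^4\sigma)$. The norms of $\Psi_t$ and $\psi_t$ are conserved, so
$$\norm{\Psi_t-U_\LL(t)P\Psi_0}^2\ls nT(\eps^2+\lambda^{-1})+n^4\sigma T(nT+\lambda)\ls n^5T^2\delta^{1/6}.$$
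The trace distance of the corresponding density matrices is at most twice the distance of these vectors.\qed

\begin{thebibliography}{99}

\bibitem{B1} L.~Bo{\ss}mann. Derivation of the 1d NLS equation from the 3d quantum many-body dynamics of strongly confined bosons. arXiv:1803.11011, 2018.

\bibitem{B2} L.~Bo{\ss}mann. Derivation of the 2d Gross--Pitaevskii equation for strongly confined 3d bosons. arXiv:1907.04547, 2019.

\bibitem{BT} L.~Bo{\ss}mann and S.~Teufel. Derivation of the 1d Gross--Pitaevskii equation from the 3d quantum many-body dynamics of strongly confined bosons. arXiv:1803.11026, 2018.

\bibitem{BR} O.~Bratteli and D.~W. Robinson. {\em Operator Algebras and Quantum Statistical Mechanics 2}. Springer, second edition, 1997.

\bibitem{Bu} D.~Buchholz. The resolvent algebra of non-relativistic Bose fields: observables, dynamics and states. {\em Commun. Math. Phys.}, 362:949--981, 2018.

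\bibitem{CH} X.~Chen and J.~Holmer. Focusing quantum many-body dynamics II: The rigorous derivation of the 1d focusing cubic nonlinear Schr\"odinger equation from 3d. {\em Anal. PDE}, 10:589--633, 2017.

\bibitem{CFKS} H.~L. Cycon, R.~G. Froese, W.~Kirsch, and B.~Simon. {\em Schr\"odinger Operators}. Springer, 1987.

\bibitem{DG} J.~Derezi\'nski and C.~G\'erard. Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians. {\em Rev. Math. Phys.}, 11:383--450, 1999.

\bibitem{DF} R.~L. Dobrushin and J.~Fritz. Non-equilibrium dynamics of one-dimensional infinite particle systems with a hard-core interaction. {\em Commun. Math. Phys.}, 55:275--292, 1977.

\bibitem{Dy} F.~J. Dyson. Ground-state energy of a hard-sphere gas. {\em Phys. Rev.}, 106:20--26, 1957.

\bibitem{FLS} J.~Faupin, M.~Lemm, and I.~M. Sigal. On Lieb--Robinson bounds for the Bose--Hubbard model. {\em Commun. Math. Phys.}, 394:1011--1037, 2022.

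\bibitem{GNRS} M.~Gebert, B.~Nachtergaele, J.~Reschke, and R.~Sims. Lieb--Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\R^d$. {\em Ann. Henri Poincar\'e}, 21:3609--3637, 2020.

\bibitem{HLS} B.~Hinrichs, M.~Lemm, and O.~Siebert. On Lieb--Robinson bounds for a class of continuum fermions. {\em Ann. Henri Poincar\'e}, 26, 2025.

\bibitem{KT} J.~von Keler and S.~Teufel. The NLS limit for bosons in a quantum waveguide. {\em Ann. Henri Poincar\'e}, 17:3321--3360, 2016.

\bibitem{KWW} T.~Kinoshita, T.~Wenger, and D.~S. Weiss. A quantum Newton's cradle. {\em Nature}, 440:900--903, 2006.

\bibitem{KVS} T.~Kuwahara, T.~V. Vu, and K.~Saito. Effective light cone and digital quantum simulation of interacting bosons. {\em Nat. Commun.}, 15:2520, 2024.

\bibitem{La} O.~E. Lanford. The classical mechanics of one-dimensional systems of infinitely many particles. I. An existence theorem. {\em Commun. Math. Phys.}, 9:176--191, 1968.

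\bibitem{Le} M.~Lewin. Geometric methods for nonlinear many-body quantum systems. {\em J. Funct. Anal.}, 260:3535--3595, 2011.

\bibitem{LL} E.~H. Lieb and W.~Liniger. Exact analysis of an interacting Bose gas. I. The general solution and the ground state. {\em Phys. Rev.}, 130:1605--1616, 1963.

\bibitem{LR} E.~H. Lieb and D.~W. Robinson. The finite group velocity of quantum spin systems. {\em Commun. Math. Phys.}, 28:251--257, 1972.

\bibitem{LSSY} E.~H. Lieb, R.~Seiringer, J.~P. Solovej, and J.~Yngvason. {\em The Mathematics of the Bose Gas and its Condensation}. Birkh\"auser, 2005.

\bibitem{LSY} E.~H. Lieb, R.~Seiringer, and J.~Yngvason. One-dimensional behavior of dilute, trapped Bose gases. {\em Commun. Math. Phys.}, 244:347--393, 2004.

\bibitem{MSS} I.~E. Mazets, T.~Schumm, and J.~Schmiedmayer. Breakdown of integrability in a quasi-1D ultracold bosonic gas. {\em Phys. Rev. Lett.}, 100:210403, 2008.

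\bibitem{Ol} M.~Olshanii. Atomic scattering in the presence of an external confinement and a gas of impenetrable bosons. {\em Phys. Rev. Lett.}, 81:938--941, 1998.

\bibitem{Ro} M.~Rosenzweig. The mean-field limit of the Lieb--Liniger model. arXiv:1912.07585, 2019.

\bibitem{SBDD} M.~Schemmer, I.~Bouchoule, B.~Doyon, and J.~Dubail. Generalized hydrodynamics on an atom chip. {\em Phys. Rev. Lett.}, 122:090601, 2019.

\bibitem{SY} R.~Seiringer and J.~Yin. The Lieb--Liniger model as a limit of dilute bosons in three dimensions. {\em Commun. Math. Phys.}, 284:459--479, 2008. arXiv:0709.4022.

\bibitem{Si} Ya.~G. Sinai. Construction of dynamics in one-dimensional systems of statistical mechanics. {\em Theor. Math. Phys.}, 11:487--494, 1972.

\end{thebibliography}
\end{document}
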